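# Stabilization of the relative trace formula for twisted unitary Friedberg–Jacquet periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We stabilize the elliptic part, singular terms included, of the relative trace formula for the symmetric varieties $\mathrm U_{2n}/\mathrm{Res}_{L/F}\mathrm U_n$ over any number field. When the unitary group is definite at one real place, this is the entire trace formula, and we deduce an endoscopic identity between global relative characters. We prove the required smooth transfer at every finite place, and for a dense space of functions at the real places, and we extend it to singular orbits. These local results follow from the compatibility of transfer with a Weil representation of $\mathrm{SL}_2$, which we derive from the fundamental lemmas of Leslie and Hameister–Leslie.

## 1. Introduction

Let $E/F$ be a quadratic extension of number fields and let $L$ be a quadratic étale $F$-algebra. The twisted unitary Friedberg–Jacquet periods of Leslie, Xiao and Zhang [LXZ1] are the periods of automorphic forms on $G=\mathrm U_{2n}$ over the symmetric subgroup $H=\mathrm{Res}_{L/F}\mathrm U_n$. In this paper we stabilize their relative trace formula. For arbitrary $F$, $E$ and $L$ we treat every elliptic term, regular or not. When $G$ is compact at one real place there are no other terms, so the stabilization is complete.

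### 1.1. Background and motivation

The conjecture of [LXZ1] relates these periods to central $L$-values. The proposed proof compares the relative trace formula for $H\backslash G/H$ with one for $\mathrm{GL}_{2n}$. The unitary formula is not stable, because a geometric orbit contains several rational ones. In [LXZ2], most of the unstable terms are removed by a condition on the test function.

Leslie has developed a theory of relative endoscopy to account for these terms. He pre-stabilizes the regular elliptic terms in [L4], where he also announces a stabilization conditional on the local conjectures. The fundamental lemma was proved by Leslie [L2, L3] in the *unitary case* $L=F\times F$. It was recently proved by Hameister and Leslie [HL] in the *Siegel case* $L=E$. Together with parabolic descent, these two cases cover almost all places of a twisted global pair.

Three problems remained.

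1. Smooth transfer, conjectured in [L1] and [LXZ1], was known only for restricted classes of functions. It is also needed at the places where $E\otimes L$ is a field, which belong to neither case.
2. The singular orbits contribute to the trace formula and must be matched.
3. The local endoscopic varieties do not globalize in the evident way (Remark 1.4).

### 1.2. Main Theorems

Write $\mathcal X_n$ for the stack $H\backslash G/H$. A test function on it has one component for each pure inner form of $H$. Semisimple geometric orbits are indexed by monic polynomials $a$ of degree $n$.

Over a local field, the rational orbits above a regular $a$, if there are any, form a torsor under $A^\times/N(A\otimes E)^\times$, where $A=F[T]/(a)$. This group has the character $\varepsilon=\eta_{E/F}\circ N_{A/F}$. A distribution is *stable* if it depends only on the sums of orbital integrals over these torsors. It is *$\varepsilon$-stable* if it depends only on the sums weighted by $\varepsilon$.

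For $r+s=n$ we define in §3.1 a transfer $f\mapsto f^{r,s}$ from $\mathcal X_n$ to $\mathcal X_r\times\mathcal X_s$. It prescribes stable orbital integrals on the first factor and $\varepsilon$-stable ones on the second. We call a test function *definite* at a real place if its component there is supported on the positive definite form.

Let $J_n(f)$ be the relative trace formula. Let $J_n^{\rm ell}(f)$ be the contribution of all semisimple orbits whose stabilizer has anisotropic center.

**Theorem 1.1.** *There are stable distributions $S_n$ and $\varepsilon$-stable distributions $S_n^\varepsilon$ on $\mathcal X_n(\mathbb A)$, given by the explicit sums (8.1), with the following properties. Let $f$ be a test function with transfers $f^{r,s}$.*

1. *We have*
$$J_n^{\rm ell}(f)=\sum_{r+s=n}S^*_{r,s}(f^{r,s}),$$
*where $S^*_{r,s}$ is the part of $S_r\otimes S_s^\varepsilon$ indexed by pairs of coprime polynomials.*
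2. *If $f$ is definite at one real place, then*
$$J_n(f)=\sum_{r+s=n}(S_r\otimes S^\varepsilon_s)(f^{r,s}).$$

Part (1) is the relative analogue of the theorem of Langlands and Kottwitz [K2], with coprimality in the role of $(G,H)$-regularity. The next theorem provides the transfers.

**Theorem 1.2.** *Let $F$ be a local field of characteristic zero, and let $E$ and $L$ be any quadratic étale $F$-algebras. If $F$ is non-archimedean or $E$ is split, every test function on $\mathcal X_n$ has transfers $f^{r,s}$. If $E/F=\mathbb C/\mathbb R$, this holds for a dense space of test functions, and for every definite one.*

In the definite case both sides can be expanded spectrally. For a system $c$ of Hecke eigenvalues at the split places, let $J_{n,c}$ be the sum of the global relative characters of the automorphic representations with eigenvalues $c$ (see §8.2).

**Theorem 1.3.** *In the situation of Theorem 1.1(2), suppose that at a second place $f$ has compact support in the regular elliptic set. Then the transfers can be chosen so that, for every $c$,*
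$$J_{n,c}(f)=\sum_{r+s=n}\ \sum_{c_1\oplus c_2=c}(J_{r,c_1}\otimes J_{s,c_2})(f^{r,s}).$$

No temperedness is assumed. For a totally definite group over $F\ne\mathbb Q$, the second place may be taken to be real. Relative characters of compact groups are real-analytic, so the support condition then excludes no representation.

**Remark 1.4.** At a place inert in $E$, the second endoscopic factor in [L2] and [HL] is of unitary type. At a place split in $E$, parabolic descent gives a factor of the same type as $\mathcal X_n$. If $E\otimes L$ is a field, no quadratic algebra has these completions, since it would be inert on a set of density $1/4$. This is why we keep $L$ in the second factor and twist by $\varepsilon$.

Locally the two descriptions agree. In the unitary case $\varepsilon$ is a sign attached to the pure inner form. In general we prove that $\varepsilon$-stable orbital integrals transfer from $L$ to the third quadratic subalgebra $L^\vee$ of $E\otimes L$ (Theorem 6.2). For $L=E$ the algebra $L^\vee$ is split, which recovers the Siegel × unitary endoscopic variety of [HL].

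We do not treat the non-elliptic terms that occur when $H$ is isotropic, nor the inner forms of $G$ attached to division algebras. At indefinite real places we prove only density of the transferable functions.

### 1.3. The method

The central local result is that transfer on the tangent space commutes with the Weil representation (Theorem 5.2). As in Waldspurger [W1], and C. Zhang [ZC] for the Guo–Jacquet pair, we deduce this from the fundamental lemma by Poisson summation. Their proofs need delicate test functions at the bad places. We avoid these by using the whole group $\mathrm{SL}_2$: a rational element close to the identity at the bad places fixes any given test functions there. The use of this $\mathrm{SL}_2$-action on orbital integrals comes from Beuzart-Plessis [BP] and W. Zhang [Z2].

Transfer then follows by descent and an uncertainty principle, following [Z1] and [Xu]. Fourier inversion gives the singular terms; compare [CZ] for the Jacquet–Rallis formula. The vanishing of the non-coprime terms at a definite place is modeled on Kottwitz [K4].

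### 1.4. Structure of the article

In §2 we describe all the varieties by linear algebra. In §3 we define transfer, prove descent and recall the fundamental lemma. Section 4 contains the pre-stabilization. Sections 5, 6 and 7 treat the Weil representation, smooth transfer and singular orbital integrals. The global theorems are proved in §8.

## 2. Invariant theory

In this section $F$ is any field of characteristic zero. Write $E=F[\sqrt\tau]$ and $L=F[\theta]$ with $\theta^2=d$. Either algebra may be split. Put $K=E\otimes L$.

### 2.1. Three symmetric spaces

A *Hermitian module of rank $n$* is a free $K$-module $V$ of rank $n$ with a nondegenerate Hermitian form $h\colon V\times V\to E$ for which $\theta$ is self-adjoint. Let $G_V$ be the unitary group of $h$, and let $H_V$ be the centralizer of $\theta$. The groups $H_V$ are the pure inner forms of $\mathrm{Res}_{L/F}\mathrm U_n$.

Fix a polynomial $\delta\in F[T]$. Let $X_V$ be the variety of pairs $(t,z)$ of self-adjoint $E$-linear endomorphisms of $V$ such that
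$$t\theta=\theta t,\qquad tz=zt,\qquad z\theta=-\theta z,\qquad z^2=\delta(t),$$
and such that $\chi(t,z):=\det_K(T-t)$ has coefficients in $F$. The last condition says that $\operatorname{tr}(\theta t^k)=0$ for all $k$. Note that $\operatorname{tr}(\theta t^k\delta(t))=0$ holds automatically.

Let $\mathcal X_n(F)$ be the groupoid of all triples $x=(V,t,z)$, and let $\mathfrak c_n$ be the space of monic polynomials of degree $n$. We use three choices of $\delta$.

**The variety**, $\delta=\tau(T^2-1)$. View $G_V/H_V$ as the variety of self-adjoint $j$ with $j^2=d$ and $\operatorname{tr}j=0$. The formulas
$$t=\frac{\theta j+j\theta}{2d},\qquad z=\sqrt\tau\,\frac{\theta j-j\theta}{2d},\qquad j=\theta\Big(t+\frac z{\sqrt\tau}\Big)$$
identify it with $X_V$.

**The tangent space**, $\delta=T$. Here $X_V$ is the vector space of self-adjoint $z$ anticommuting with $\theta$. It has dimension $2n^2$. In the unitary case $V=W_1\oplus W_2$ and $X_V=\operatorname{Hom}(W_2,W_1)$. In the Siegel case $X_V$ is the space of pairs of Hermitian matrices.

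**The Lie algebra**, $\delta\in F^\times$. Now $\theta$ and $z$ generate the quaternion algebra $D=(d,\delta)$. For fixed $(V,z)$, the element $t$ runs over the self-adjoint part of $B=\operatorname{End}_{D\otimes E}(V)$, which is a copy of the Lie algebra of $\mathrm U(B)$. If $D\otimes E$ is split, Morita equivalence identifies $\mathcal X_n(F)$ with the groupoid of $n$-dimensional Hermitian spaces $W$ with a self-adjoint endomorphism.

In each case $\chi$ is the categorical quotient; see [JR] and [LXZ1, §3].

### 2.2. Semisimple orbits

A point $x$ is *semisimple* if $V$ is a semisimple module under $E,\theta,t,z$. Equivalently, its orbit is closed. Write $a=\chi(x)=\prod p^{m_p}$ with the $p$ irreducible, and put $F_p=F[T]/(p)$.

Then $V=\bigoplus V_p$, with $V_p$ free of rank $m_p$ over $K\otimes F_p$. If $p\mid\delta$, then $z=0$ on $V_p$. Otherwise $V_p$ is a module over a quaternion algebra over $E\otimes F_p$. So $a$ determines the module $V$.

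The endomorphism algebra $B_x$ of this module is an Azumaya algebra over $E\otimes Z_a$, where
$$Z_a=\prod_{p\mid a}Z_p,\qquad Z_p=\begin{cases}F_p& p\nmid\delta,\\ L\otimes F_p&p\mid\delta.\end{cases}$$
The stabilizer of $x$ is $H_x=\mathrm U(B_x)$.

For a self-adjoint $c\in B_x^\times$, the *twist* $x_c$ is obtained by replacing $h$ with $h(c\,\cdot,\cdot)$. Every semisimple point over $a$ is a twist of $x$, and the isomorphism classes of twists form $H^1(F,H_x)$. We put
$$\operatorname{inv}(x,x_c)=\operatorname{Nrd}(c)\in Z_a^\times/N(E\otimes Z_a)^\times .$$

We call $a$ *elliptic* if $E\otimes Z$ is a field for every field factor $Z$ of $Z_a$. We call $a$ *regular* if it is separable and prime to $\delta$. In the regular case all points over $a$ are semisimple, $Z_a=F[T]/(a)$, and $H_x$ is a torus.

**Definition 2.1.** An idempotent $\kappa=(\kappa_p)\in Z_a$ is *even* if all the degrees $[\kappa_pZ_p:F_p]$ are even. It is *odd* if they are all odd.

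For regular $a$, the only even idempotent is $0$ and the only odd one is $1$. Sorting the factors $p$ by parity gives the following.

**Lemma 2.2.** *Idempotents of $Z_a$ correspond bijectively to the data of a factorization $a=a_1a_2$ into coprime monic polynomials, an even $\kappa_1\in Z_{a_1}$ and an odd $\kappa_2\in Z_{a_2}$.* ∎

### 2.3. Endoscopic data

A datum $\mathfrak e$ consists of a stack $\mathcal X^{\mathfrak e}$ with base $\mathfrak c^{\mathfrak e}$, a finite map $\nu\colon\mathfrak c^{\mathfrak e}\to\mathfrak c_n$, a functor $\iota$ over $\nu$, and a function $R$ on $\mathfrak c^{\mathfrak e}$. Call $b\in\mathfrak c^{\mathfrak e}$ *strongly regular* if $\nu(b)$ is regular. The datum also attaches to each such $b$ an idempotent $\kappa_b\in Z_{\nu(b)}$.

**The datum $(r,s)$**, for $r+s=n$. Here $\mathcal X^{\mathfrak e}=\mathcal X_r\times\mathcal X_s$, $\nu(a_1,a_2)=a_1a_2$, and $\iota$ is the orthogonal sum. We take $\kappa_b=(0,1)\in Z_{a_1}\times Z_{a_2}$ and
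$$R(a_1,a_2)=\prod_{a_1(\alpha)=a_2(\beta)=0}(\beta-\alpha).$$

**The datum $\vee$.** Here $\mathcal X^{\mathfrak e}$ is the stack $\mathcal X_n$ formed with the same $\delta$ and with $L^\vee=F[\theta^\vee]$, where $(\theta^\vee)^2=d\tau$. We take $\nu=\mathrm{id}$, $R=1$ and $\kappa_b=1$. Where $z$ is invertible, we put
$$\iota(V,h,\theta^\vee,t,z)=\big(V,\ h(z\,\cdot,\cdot),\ \theta^\vee/\sqrt\tau,\ t,\ z\big).$$
The operator $\theta^\vee/\sqrt\tau$ is skew-adjoint for $h$ and anticommutes with $z$, so it is self-adjoint for the new form.

In both cases, for strongly regular $b$, the functor $\iota$ is an equivalence between the fibers over $b$ and $\nu(b)$. It commutes with twisting.

## 3. Orbital integrals

In this section $F$ is a local field of characteristic zero and $\eta=\eta_{E/F}$.

### 3.1. Transfer

A *test function* $f\in\mathcal S(\mathcal X_n)$ consists of a Schwartz function $f_V$ on $X_V(F)$, tensored with a Haar measure on $H_V(F)$, for each isomorphism class of $V$. It is *supported over* $U\subset\mathfrak c_n(F)$ if $\chi$ maps its support into a compact subset of $U$. The same definitions apply to products.

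For semisimple $x$, let $O(f,x)$ be the orbital integral. The stabilizers of the points over a given $a$ are inner forms of each other, and we give them compatible measures. For an idempotent $\kappa\in Z_a$ put $\langle\kappa,c\rangle=\eta(N_{\kappa Z_a/F}(\kappa c))$, and
$$O^\kappa(f,x)=\sum_{x'}e(H_{x'})\,\langle\kappa,\operatorname{inv}(x,x')\rangle\,O(f,x').$$
Here $x'$ runs over the classes of semisimple points over $a$, and $e$ is the Kottwitz sign [K1].

For regular $x$ write $SO=O^0$ and $SO^\varepsilon=O^1$. A distribution is *stable* if it kills every $f$ with $SO(f,x)=0$ for all regular $x$. We define *$\varepsilon$-stable* distributions in the same way, using $SO^\varepsilon$.

Suppose $D_1$ is stable and $D_2$ is $\varepsilon$-stable. Then $D_1\otimes D_2$ kills every function that is killed by all $SO\otimes SO^\varepsilon$, as one sees one variable at a time. The same holds for any number of factors of either kind.

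**Definition 3.1.** Put $\Delta(b)=\eta(R(b))\,|R(b)|$. Functions $f\in\mathcal S(\mathcal X_n)$ and $f'\in\mathcal S(\mathcal X^{\mathfrak e})$ *match*, and $f'$ is a *transfer* of $f$, if
$$O^{\kappa_b}(f',y)=\Delta(b)\,O^{\kappa_b}(f,\iota y)\tag{3.1}$$
for every $y$ over a strongly regular $b$.

### 3.2. Semisimple descent

Fix $a=\prod p^{m_p}$, and let $\lambda_p\in F_p$ be the class of $T$. If $p\mid\delta$, put $\delta_p=T$ and $c_p=1/\delta'(\lambda_p)$. Otherwise put $\delta_p=\delta(\lambda_p)$ and $c_p=1$. Then
$$\delta(\lambda_p+c_pT)=\delta_p\,u_p(T)^2$$
for a convergent algebraic power series $u_p$ with $u_p(0)=1$.

Let $\mathcal Y_p$ be the stack $\mathcal X_{m_p}$ formed over $F_p$ with $E\otimes F_p$, $L\otimes F_p$ and $\delta_p$. It is a tangent space or a Lie algebra. Put $\mathcal Y=\prod\mathcal Y_p$. Over a neighborhood of the origin $(T^{m_p})_p$ of its base, define
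$$\Psi\big((V_p,h_p,t_p,z_p)_p\big)=\bigoplus_p\big(V_p,\ \operatorname{tr}_{F_p/F}h_p,\ \lambda_p+c_pt_p,\ u_p(t_p)z_p\big).\tag{3.2}$$

**Lemma 3.2.** *There are arbitrarily small neighborhoods $U'$ of the origin and $U$ of $a$ over which $\Psi$ is an equivalence. It commutes with twisting. Every $f$ supported over $U$ is associated with some $f^\flat$ supported over $U'$, and conversely, in the sense that $O(f,\Psi y)=O(f^\flat,y)$ for all semisimple $y$. The functions associated with a dense set of $f^\flat$ are dense.*

*Proof.* Let $\chi(t,z)$ be close to $a$. Let $\lambda(t)$ be the polynomial in $t$ that acts on each generalized eigenspace by the nearest root of $a$. It is self-adjoint, is defined over $F$, and depends analytically on $t$. It makes $V$ a module over $\prod F_p$. Solving (3.2) for $h_p,t_p,z_p$ gives an inverse to $\Psi$.

The possible values of $\lambda(t)$ on a given $V$ are the $F$-points of a homogeneous space under $H_V$. They form finitely many open orbits, indexed by the classes $V'=(V_p)$ with sum $V$. Hence
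$$X_V(F)|_U=\bigsqcup_{V'}H_V(F)\times^{H_{V'}(F)}Y_{V'}(F)|_{U'},$$
where $Y_{V'}=\prod X_{V_p}$. This is an isomorphism of Nash manifolds in the archimedean case.

Take Schwartz functions on the spaces $H_V(F)\times Y_{V'}(F)|_{U'}$. Integrate them over $H_{V'}(F)$ to obtain $f$, and over $H_V(F)$ to obtain $f^\flat$. Both maps are continuous, open and surjective. By Fubini's theorem the two functions have the same orbital integrals. ∎

We record two consequences.

**(D1)** If $R(b)\ne0$, then $\mathcal X_r\times\mathcal X_s$ near $b$ and $\mathcal X_n$ near $\nu(b)$ have the same model $\mathcal Y$. Their spaces of semisimple orbital integrals are therefore identified by $\iota$ near $b$.

**(D2)** Near a regular $a$, the groupoid $\mathcal X_n(F)$ is the product of the base and the fiber. So regular orbital integrals are smooth, and any smooth compactly supported function on the set of regular orbits is an orbital integral.

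### 3.3. The split case

We call the data *unramified* if $F$ is non-archimedean of odd residue characteristic, and $d$, $\tau$ and the leading coefficient of $\delta$ are units. There is then exactly one $V$ with a self-dual $\mathcal O_K$-lattice. The *basic function* $\mathbf 1$ is the characteristic function of $X_V(\mathcal O)$, with $\operatorname{vol}H_V(\mathcal O)=1$.

**Lemma 3.3.** *Suppose $E$ is split. There is a linear transfer map $f\mapsto f^{\mathfrak e}$, which sends $\mathbf 1$ to $\mathbf 1$ in the unramified case. For the variety and $\mathfrak e=(r,s)$, it then sends $\phi*\mathbf 1$ to $\phi_P*\mathbf 1$. Here $\phi$ is in the spherical Hecke algebra of $\mathrm{GL}_{2n}(F)$, and $\phi_P$ is its normalized constant term on $\mathrm{GL}_{2r}\times\mathrm{GL}_{2s}$.*

*Proof.* A Hermitian module is now the same as a free $L$-module $W$, with $G=\mathrm{GL}_F(W)$ and $H=\mathrm{GL}_L(W)$. For $\mathfrak e=\vee$, the functor $\iota$ extends to an isomorphism of stacks. For the Lie algebra, the assertion is ordinary parabolic descent on an inner form of $\mathfrak{gl}_n$.

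In the remaining cases write $W=W'\oplus W''$, with ranks $r$ and $s$. Let $P=MN\subset G$ be the stabilizer of $W'$. Split its nilradical $\mathfrak n=\mathfrak n^+\oplus\mathfrak n^-$ into $L$-linear and $L$-antilinear parts. Put $\rho(m)=\det(m_1)^s\det(m_2)^{-r}$. The modulus character of $P$ is $|\rho|^2$, and $M\cap H$ acts on each of $\mathfrak n^\pm$ with determinant $\rho$.

Average $f$ over a maximal compact subgroup of $H(F)$. For the tangent space and the variety respectively, put
$$f^{\mathfrak e}(z)=\int_{\mathfrak n^-}f(z+Y)\,dY,\qquad f^{\mathfrak e}(m\cdot\theta)=|\rho(m)|\int_{\mathfrak n^-}f\big(m(1+Y)\cdot\theta\big)\,dY .$$

The element $1+X$ of $N\cap H$ moves $Y=0$ to $Y=[X,z]$, respectively to the $\mathfrak n^-$-component of $m^{-1}Xm$. These linear maps $\mathfrak n^+\to\mathfrak n^-$ have determinant $R$, respectively $R\rho(m)^{-1}$, up to a constant that is a unit in the unramified case. To check this, work over $\bar F$ at a generic point. By equivariance under $M\cap H$, we may assume that $z$, respectively $m$, is a sum of $2\times2$ blocks, which are rotations in the second case. The map is then a sum of $rs$ maps of planes, with determinants $\pm(\beta-\alpha)$, respectively $\pm(\beta-\alpha)/2$.

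With $dY$ normalized to absorb the constant, the Iwasawa decomposition of $H(F)$ gives (3.1). For the tangent space it is clear that $\mathbf 1^{\mathfrak e}=\mathbf 1$. For the variety we have $(\phi*\mathbf 1)(g\cdot\theta)=\int_H\phi(gh)\,dh$. The Iwasawa decomposition then gives
$$(\phi*\mathbf 1)^{\mathfrak e}(m\cdot\theta)=\int_{M\cap H}|\rho(mh)|\int_N\phi(mhn)\,dn\,dh,$$
which is the last assertion. ∎

### 3.4. The fundamental lemma

Assume that the data are unramified and that $E$ is a field. Consider three cases $\star$: the Lie algebra, the unitary tangent space and the Siegel tangent space. Let $\varepsilon(x)$ be respectively $\eta(\det W)$, $\eta(\det W_1)$, and $\eta$ of the determinant of the first Hermitian matrix. Let $\star'$ be the Lie algebra in the first case, and the unitary tangent space in the other two.

If the residue characteristic exceeds a bound depending only on $n$, then for strongly regular $b=(a_1,a_2)$ we have
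$$\Delta(b)\sum_{\chi(x_1)=a_1,\ \chi(x_2)=a_2}\varepsilon(x_2)\,O(\mathbf 1^\star,x_1\oplus x_2)=SO(\mathbf 1^\star,a_1)\,SO(\mathbf 1^{\star'},a_2).\tag{3.3}$$
The three cases are the theorems of Laumon–Ngô [LN] (with [W2]), Leslie [L2], and Hameister–Leslie [HL, Theorem 1.2 and Corollary 1.3].

The factor $\eta(R)$ accounts for the normalization by Kostant sections. The section over $a$ is given by the form $\operatorname{tr}(v\bar w/a'(T))$. Its $a_2$-component is the section over $a_2$ twisted by $a_1(T)^{-1}$, which has norm $R^{-1}$.

In the unitary case both sides of (3.3) vanish unless $a_1(0)$ and $a_2(0)$ have even valuation. Indeed, the left side is an empty sum of nonzero terms if $a_1(0)a_2(0)$ has odd valuation. Moreover, twisting by $t$ amounts to replacing $\theta$ by $-\theta$. This preserves $O(\mathbf 1,\cdot)$ and multiplies $\varepsilon(x_2)$ by $\eta(a_2(0))$.

**Proposition 3.4.** *For unramified data with residue characteristic large in terms of $n$, the basic functions match for every $\mathfrak e$ and each of the three choices of $\delta$.*

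*Proof.* By Lemma 3.3 we may assume that $E$ is a field. Consider first the Lie algebra and the tangent space. For the datum $(r,s)$, apply (3.3) to $(r,s)$ and to $(0,s)$.

For $\vee$ and the Lie algebra, $z$ is a unit, so $\iota$ preserves self-dual lattices. For $\vee$ and the tangent space, $\iota$ exchanges the unitary and Siegel cases, and we apply (3.3) to $(0,n)$. Both sides of (3.1) vanish if $a(0)$ has odd valuation. Otherwise $\varepsilon(\iota y)=\varepsilon(y)$, and the two sides agree.

For the variety we argue by descent, as in [L3] and [HL, Appendix A]. We may assume that $a$ is integral. Factor its reduction as $\prod\bar p^{\,m_p}$, and choose monic lifts $p$, lifting $T\pm1$ to $T\pm1$. The fields $F_p$ are unramified and $u_p\in1+T\mathcal O_{F_p}[[T]]$. Thus (3.2) makes sense for all topologically nilpotent $t_p$.

By Hensel's lemma, $\lambda(t)\in\mathcal O[t]$. So $\Psi$ is an equivalence that identifies the self-dual lattices stable under $\theta,t,z$. It therefore preserves the orbital integrals of $\mathbf 1$. Up to a unit, $R$ is the product of the norms of the resultants on the $\mathcal Y_p$. Finally $\Psi$ commutes with $\iota$; for $\vee$ this holds because $u_p(t_p)$ is a square. The assertion now follows from the previous cases. ∎

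## 4. Pre-stabilization

Now $F$ is a number field and $E$ is a field. A global test function is a product $f=\bigotimes f_v$ with $f_v=\mathbf 1$ for almost all $v$. For the variety, we require the archimedean components to be supported over compact sets.

By the Hasse principle, $f$ has a nonzero component $f_V$ for only finitely many global $V$. When the integrals converge, put
$$J_n(f)=\sum_V\int_{[H_V]}\ \sum_{x\in X_V(F)}f_V(h^{-1}x)\,dh .$$
If $f$ comes from a function on a single $G_V(\mathbb A)$, this is the usual double period of the automorphic kernel.

For elliptic $a$, let $J_a(f)=\sum_x\operatorname{vol}([H_x])\,O(f,x)$, summed over the rational semisimple classes over $a$. We use Tamagawa measures on the stabilizers. Thus $J_n^{\rm ell}=\sum_aJ_a$.

For an idempotent $\kappa\in Z_a$ put $O_a^\kappa(f)=\prod_vO^\kappa(f_v,x)$, where $x$ is any rational semisimple point over $a$. By reciprocity this does not depend on $x$. We set $O_a^\kappa(f)=0$ if there is no such point.

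**Proposition 4.1.** *For elliptic $a$ we have $J_a(f)=\sum_\kappa O_a^\kappa(f)$, summed over all idempotents of $Z_a$.*

*Proof.* Fix a rational semisimple $x$ over $a$. For almost all $v$, a stable self-dual lattice in a semisimple point over $a$ is a unimodular Hermitian module of fixed rank over a fixed Azumaya algebra. Such a module is unique up to isometry. So at these places only the class of $x$ contributes, and all the sums are finite.

Let $k$ be the number of field factors of $Z_a$. Then $H_x$ is a product of $k$ Weil restrictions of unitary groups. It and its inner forms satisfy the Hasse principle and have Tamagawa number $2^k$ [K3]. By [K2, §2], a class in $\bigoplus_vH^1(F_v,H_x)$ is global exactly when its reduced norm is trivial in
$$\mathbb A_{Z_a}^\times/Z_a^\times N(\mathbb A^\times_{E\otimes Z_a})\cong\{\pm1\}^k .$$
The characters of this group are the products $\prod_v\langle\kappa,\cdot\rangle$. The Kottwitz signs of a global group have product $1$. Fourier inversion on $\{\pm1\}^k$ gives the result. ∎

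The same formula holds for the trace formula $J^{\mathfrak e}$ of $\mathcal X^{\mathfrak e}$.

Let $u$ be a place that does not split in $E$. Call $f'_u\in\mathcal S(\mathcal X^{\mathfrak e})$ *pure* if it is supported over the strongly regular elliptic set and
$$O(f'_u,y_c)=\langle\kappa_b,c\rangle\,O(f'_u,y)$$
for all $y$ and $c$. Over an elliptic point, distinct idempotents give distinct characters. So a pure function satisfies $O^\kappa(f'_u,y)=0$ for all $\kappa\ne\kappa_b$.

**Lemma 4.2.** *Consider the tangent space. Let $u$ be finite, and let $y_u\in\mathcal X^{\mathfrak e}(F_u)$ be strongly regular and elliptic, lying over $b_u$. There are a neighborhood $\Omega$ of $b_u$ on which $\nu$ is injective, and a matching pair $(f_u,f'_u)$ with $O^{\kappa_{b_u}}(f'_u,y_u)\ne0$, with the following property. For all Schwartz functions $f,f'$ with these components at $u$,*
$$J_n(f)=\sum_{b\in\mathfrak c^{\mathfrak e}(F)\cap\Omega}O^{\kappa_b}_{\nu(b)}(f),\qquad J^{\mathfrak e}(f')=\sum_{b\in\mathfrak c^{\mathfrak e}(F)\cap\Omega}O_b^{\kappa_b}(f'),$$
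*with absolute convergence. In particular $J_n(f)=J^{\mathfrak e}(f')$ if $f$ and $f'$ match everywhere.*

*Proof.* Take $\Omega$ small. By (D2), choose a pure $f'_u$ supported over $\Omega$ with $O(f'_u,y_u)\neq0$. Then choose $f_u$ supported over $\nu(\Omega)$ with $\Delta(b)O(f_u,\iota y)=O(f'_u,y)$ for all $y$ over $\Omega$. Over $\nu(b)$, for $b\in\Omega$, only the $\kappa_b$-integral of $f_u$ can be nonzero. Hence the pair matches.

Only regular elliptic points contribute globally. To prove convergence, let $A$ be a maximal split torus of $H_V$ and let $z$ be such a point. No nontrivial cocharacter of $A$ contracts $z$ to a limit. Indeed, the limit would have the same polynomial, hence an anisotropic stabilizer, and would be fixed by the cocharacter. So the weights of $A$ occurring in $z$ contain the origin in the interior of their convex hull. For $z$ in a fixed lattice, $\|\alpha^{-1}z\|$ therefore grows at least like a fixed positive power of the norm of $\alpha$, for $\alpha$ in the split part of a Siegel set. The sum of $|f_V(h^{-1}z)|$ over these $z$ is thus rapidly decreasing on Siegel sets.

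Now apply Proposition 4.1. A term $(a,\kappa)$ survives at $u$ only if $a=\nu(b)$ and $\kappa=\kappa_b$ for some $b\in\Omega$. This $b$ is rational, because $a$ and $\kappa$ are. The last assertion follows from the product formula for $\Delta$. ∎

## 5. The Weil representation

In this section $\delta=T$, and $F$ is local unless stated otherwise.

The space $X_V$ carries the nondegenerate quadratic form $q(z)=\operatorname{tr}_K(z^2)$. The algebra $L^\vee=F[\sqrt\tau\,\theta]$ acts on $X_V$ by left multiplication, and $q(\ell z)=N(\ell)q(z)$. So $q$ comes from a Hermitian form of rank $n^2$ over $L^\vee$. Its discriminant character is therefore $\eta_{L^\vee}^{\,n}$.

Fix an additive character $\psi$. The Weil representation $\omega$ of $\mathrm{SL}_2(F)$ acts on each $f_V$ by
$$\omega\begin{pmatrix}1&\beta\\0&1\end{pmatrix}f_V=\psi(\beta q)f_V,\qquad \omega\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}f_V(z)=\eta_{L^\vee}(\lambda)^n|\lambda|^{n^2}f_V(\lambda z).$$
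The Weyl element acts by $\mathcal Ff_V=\gamma_V\hat f_V$, where $\gamma_V$ is the Weil index. We define $\omega$ on $\mathcal S(\mathcal X^{\mathfrak e})$ in the same way.

**Lemma 5.1.** *Upper triangular matrices take matching pairs to matching pairs. If $E$ is split, the map of Lemma 3.3 commutes with all of $\mathrm{SL}_2(F)$.*

*Proof.* The function $q$ factors through the base and is preserved by $\iota$. This settles the unipotent matrices.

For $(r,s)$, scaling $z$ by $\lambda$ multiplies $\Delta$ by $|\lambda|^{2rs}$, and $n^2=r^2+s^2+2rs$. For $\vee$, the point $\iota(\lambda y)$ is the twist of $\lambda\,\iota(y)$ by $\lambda$. This twist multiplies $SO^\varepsilon$ by $\eta(\lambda)^n=(\eta_L\eta_{L^\vee})(\lambda)^n$, as required.

In the split case, $X_V$ is the orthogonal sum of $X_{V_1}\times X_{V_2}$ and a hyperbolic space in which $\mathfrak n^-$ is a Lagrangian. Integration over a Lagrangian is an $\mathrm{SL}_2(F)$-invariant functional. ∎

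**Theorem 5.2.** *Over any local field of characteristic zero, if $f$ and $f'$ match, then so do $\omega(g)f$ and $\omega(g)f'$ for every $g\in\mathrm{SL}_2(F)$.*

*Proof.* Rename the local field $F_0$ and the matching pair $(f_0,f'_0)$.

*Step 1: globalization.* Choose a number field $F$ with a place $v_0$ such that $F_{v_0}=F_0$. We require all archimedean places other than $v_0$ to be complex, and we require at least one such place $w$. Globalize $E$ and $L$, with $E$ a field. Changing $\psi$ composes $\omega$ with an automorphism of $\mathrm{SL}_2$, the same on both sides. So we may assume that $\psi$ is global.

Fix a finite place $u\ne v_0$ that is inert in $E$. Strongly regular elliptic points exist over $F_u$: take sums of points of rank one. Apply weak approximation, first to the Hermitian forms and then to $z$. It shows that the rational points $y$ of $\mathcal X^{\mathfrak e}$ that are strongly regular and elliptic at $u$ are dense at $v_0$. By (D2), it suffices to prove (3.1) at such a point $y$. Let $b$ be its image in the base.

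*Step 2: test functions.* Let $\Sigma$ be a finite set of places containing $v_0$, $u$ and the archimedean places. Take it so large that, outside $\Sigma$, Proposition 3.4 applies, $\mathrm{SL}_2(\mathcal O_v)$ fixes the basic functions, and $O^{\kappa_b}(\mathbf 1,y)\neq0$. We choose a matching pair $(f_v,f'_v)$ at each place:

- at $v_0$, the given pair;
- outside $\Sigma$, the basic functions;
- at $u$, the pair of Lemma 4.2 for $y$;
- at archimedean $v\ne v_0$, a pair given by Lemma 3.3;
- at the remaining places of $\Sigma$, a pair given by (D2).

We arrange that $O^{\kappa_b}(f'_v,y)\ne0$ for every $v\ne v_0$.

Let $\Gamma\subset\mathrm{SL}_2(F)$ be the subgroup fixing $f_v$ and $f'_v$ at all finite $v\in\Sigma\smallsetminus\{v_0\}$. These stabilizers are open. By weak approximation $\Gamma$ is dense in $\mathrm{SL}_2(F_0)$. It therefore suffices to treat $g=\gamma^{-1}$ with $\gamma\in\Gamma$.

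*Step 3: Poisson summation.* Let $\tilde f$ and $\tilde f'$ be obtained from $\bigotimes f_v$ and $\bigotimes f'_v$ by applying $\omega(\gamma^{-1})$ at $v_0$ alone. Now apply $\omega(\gamma)$ at all places. We claim that $\omega(\gamma)\tilde f$ and $\omega(\gamma)\tilde f'$ match everywhere.

At $v_0$ and at the finite places of $\Sigma$, their components are $f_v$ and $f'_v$. At the other archimedean places, use the second part of Lemma 5.1. Outside $\Sigma$, write $\gamma$ as an upper triangular matrix times an element of $\mathrm{SL}_2(\mathcal O_v)$. Then use the fundamental lemma and the first part of Lemma 5.1. This proves the claim.

Theta series are invariant under $\mathrm{SL}_2(F)$, so Lemma 4.2 gives
$$J_n(\tilde f)=J_n(\omega(\gamma)\tilde f)=J^{\mathfrak e}(\omega(\gamma)\tilde f')=J^{\mathfrak e}(\tilde f').\tag{5.1}$$

*Step 4: isolating one term.* The group $\Gamma$ does not depend on $f_w$. So (5.1) remains true if we multiply $f_w$ and $f'_w$ by the pullbacks of a bump function on $\mathfrak c_n(F_w)$ equal to $1$ at $\nu(b)$. Let its support shrink to $\nu(b)$. By Lemma 4.2 and dominated convergence,
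$$O^{\kappa_b}_{\nu(b)}(\tilde f)=O_b^{\kappa_b}(\tilde f').$$
At each $v\ne v_0$ the local factors are nonzero and satisfy (3.1). Cancel them and use the product formula for $\Delta(b)$. What remains is (3.1) for $\omega(\gamma^{-1})f_0$ and $\omega(\gamma^{-1})f'_0$ at $y$. ∎

## 6. Smooth transfer

In this section $F$ is local. We use the following uncertainty principle for the tangent space.

**Proposition 6.1** (Jacquet–Rallis, Aizenbud–Gourevitch). *Let $D$ be an $H_V(F)$-invariant tempered distribution on $X_V(F)$. If $D$ and its Fourier transform are both supported on the nilpotent cone $\chi^{-1}(T^n)$, then $D=0$.*

By [AG, §7.3], this holds for any symmetric pair satisfying the following inequality: for each graded $\mathfrak{sl}_2$-triple, the trace of its semisimple element on the centralizer in $\operatorname{Lie}H_V$ of its nilpositive element is less than $\dim X_V$. The inequality does not depend on the rational form. For $(\mathrm{GL}_{2n},\mathrm{GL}_n\times\mathrm{GL}_n)$ it is proved in [JR, §3]; see also [AG, §7.7].

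**Theorem 6.2.** *Let $\mathcal T\subset\mathcal S(\mathcal X_n)$ be the space of functions that have a transfer for every datum $(r,s)$ and for $\vee$. For each of the three choices of $\delta$, we have $\mathcal T=\mathcal S(\mathcal X_n)$ if $F$ is non-archimedean or $E$ is split. If $E/F=\mathbb C/\mathbb R$, then $\mathcal T$ is dense.*

*Proof.* The split case is Lemma 3.3. In the rest of the proof, "dense" means "everything" when $F$ is non-archimedean.

*The Lie algebra.* For $\vee$, the functor $\iota$ is an isomorphism. For $(r,s)$, the field $E$ splits $D$, so we are dealing with unitary Lie algebras. On each of them, the Langlands–Shelstad transfer factor is a constant times $\Delta(b)\,\eta(\det W'')$, where $W''$ is the summand belonging to $a_2$; see [K5] and [Xi, §3].

Endoscopic transfer exists by [W1] and [LN] (see also [Xi]), and over $\mathbb R$ by the work of Shelstad and Bouaziz (see [CL]). It produces a function on a single pair of Hermitian spaces. On that pair $\eta(\det W'')$ is constant. So a multiple of this function satisfies (3.1).

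*Descent.* Suppose that the theorem holds for all the factors $\mathcal Y_p$ at a point $a$. We claim that the closure of $\mathcal T$ contains every function supported over a small neighborhood $U$ of $a$.

By Lemma 3.2, it suffices to transfer any $f$ associated with $f^\flat=(\varphi\circ\chi)\bigotimes f_p$. Here $\varphi\in C_c^\infty(U')$ and each $f_p$ is transferable.

For the datum $(r,s)$, the map $\nu$ is finite. So $\nu^{-1}(U)$ is a disjoint union of small neighborhoods of the points $b=(\prod p^{r_p},\prod p^{s_p})$ over $a$. On each of them, $\Psi$ identifies $\mathcal X^{\mathfrak e}$ with the product of the endoscopic stacks of type $(r_p,s_p)$ of the $\mathcal Y_p$. This is compatible with orthogonal sums and with the characters $\kappa_b$. Moreover
$$R=\xi\prod_pN_{F_p/F}R_p,$$
where $\xi$ is analytic and nowhere zero. Take a function associated with
$$(\varphi\circ\nu)\,\eta(\xi)|\xi|\,\bigotimes_pf_p^{r_p,s_p},$$
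and sum over the points $b$. The sum is a transfer of $f$.

For $\vee$ the argument is the same. The functors $\iota\Psi$ and $\Psi\iota$ differ by a twist by $u_p(t_p)$, which is a square for $U$ small.

*The tangent space.* We use induction on $n$. At $a\ne T^n$, each $\mathcal Y_p$ is a Lie algebra or a tangent space of smaller rank. By descent and a partition of unity, the closure of $\mathcal T$ contains all functions with compact support disjoint from the nilpotent cone.

Let $D=(D_V)$ be a tempered distribution vanishing on $\mathcal T$. Then each $D_V$ is supported on the cone. It is invariant, since $f-h\cdot f$ matches $0$. By Theorem 5.2, $\mathcal T$ is stable under $\mathcal F$, so the Fourier transform of $D_V$ is also supported on the cone. Proposition 6.1 gives $D=0$. Hence $\mathcal T$ is dense.

*The variety.* Descent now applies at every $a$. A partition of unity completes the proof. ∎

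**Lemma 6.3.** *Let $E/F=\mathbb C/\mathbb R$, and let $f$ be a definite test function on the variety. Then $f$ has definite transfers $f^{r,s}$ that vanish identically over the locus $R=0$.*

*Proof.* The group $H_V(\mathbb R)$ is compact. By Schwarz's theorem [S], $\int f(hx)\,dh=\Phi(\chi(x))$ for a smooth function $\Phi$ on $\mathfrak c_n(\mathbb R)$.

Each fiber contains at most one definite class, because a positive $c\in B_x$ has the form $g^*g$. An orthogonal sum is definite exactly when both summands are. Finally $\Delta=R$ is a polynomial. So we may take the pullback of $R\cdot(\Phi\circ\nu)$ to the definite form of $\mathcal X_r\times\mathcal X_s$, with the Haar measure of mass one. ∎

Theorem 6.2 and Lemma 6.3 prove Theorem 1.2. Since $\nu$ is proper, a function supported over a compact set has a transfer with the same property.

## 7. Singular orbital integrals

We keep $F$ local.

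**Theorem 7.1.** *Let $x$ be any semisimple point. The distribution $O^\kappa(\cdot,x)$ is stable if $\kappa$ is even, and $\varepsilon$-stable if $\kappa$ is odd.*

*Proof.* Multiply the test function by a cutoff on the base, apply Lemma 3.2, and treat one factor at a time. This reduces us to the origin of a tangent space or of a Lie algebra.

Let $V$ run over the classes of semisimple points over $T^n$, with stabilizers $H_V$. We may regard $f$ as a family of Schwartz functions $f_V$ on quadratic spaces. The quadratic form is $q$ for the tangent space, and the reduced trace of $t^2$ for the Lie algebra. With compatible Haar measures on the $H_V$,
$$O^\kappa(f,x)=\sum_Ve(H_V)\,\kappa(V)\,f_V(0),\qquad \kappa(V):=\langle\kappa,\operatorname{inv}(x,V)\rangle .$$
Put $i=0$ if $\kappa$ is even and $i=1$ if it is odd. Assume that $O^i(f,y)=0$ for all regular $y$. We need three facts.

*(a) We have $O^i(\mathcal Ff,y)=0$ for all regular $y$, where $\mathcal Ff_V=\gamma_V\hat f_V$.* For the tangent space, $f$ matches $0$ for the datum $(n,0)$ or $(0,n)$, so Theorem 5.2 applies. For the Lie algebra, this is the compatibility of $\gamma\hat f$ with transfer to the quasi-split inner form [W1, CL], applied to the functions $\kappa(V)f_V$.

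*(b) Let $y$ be regular, lying on $V$, and let $y_c$ lie on $V_c$. Then $\kappa(V_c)=\eta(Nc)^i\kappa(V)$.* Indeed, the reduced norm of $c$ as an endomorphism of $V$ is its norm $Nc\in F^\times$. So the ratio is $\eta(Nc)$ raised to the power $[\kappa Z_{T^n}:F]$.

*(c) The ratio $e(H_V)/\gamma_V$ is the same for $V$ and $V_c$.* There is nothing to prove if there is only one form. This covers split $E$, and the Siegel tangent space.

For the tangent space with $K$ a field, $V$ is determined by $\eta(N_{L/F}\det V)$. Twisting multiplies $N_{L/F}\det V$ by $(Nc)^2$, so $V_c\cong V$.

In the remaining cases, diagonalize the Hermitian forms. Up to constants, both $e(\mathrm U(W))$ and the Weil index of its Lie algebra equal $\eta(\det W)^{n-1}$. Up to a constant, the Weil index of $\operatorname{Hom}(W_2,W_1)$ is $\eta(\det W_1\det W_2)^n$. Twisting multiplies $\det W_1\det W_2$ by a square. This proves (c).

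By Fourier inversion,
$$O^\kappa(f,x)=\sum_V\frac{e(H_V)}{\gamma_V}\,\kappa(V)\int\mathcal Ff_V .$$
The quadratic spaces are twists of one another by cocycles in a connected group of isometries. Their self-dual measures therefore come from corresponding volume forms. Hence the density $\mu(a)\,da$ in the Weyl integration formula is independent of $V$. The right side equals
$$\int_{a\ \rm regular}\ \sum_{\chi(y)=a}\frac{e(H_{V(y)})}{\gamma_{V(y)}}\,\kappa(V(y))\,O(\mathcal Ff,y)\ \mu(a)\,da ,$$
where $V(y)$ is the form on which $y$ lies. By (b) and (c), the inner sum is a multiple of $O^i(\mathcal Ff,y)$. It vanishes by (a). ∎

**Corollary 7.2.** *Let $f$ and $f'$ match for $(r,s)$. Let $y$ be a semisimple point over $b=(a_1,a_2)$ with $R(b)\ne0$. Let $\kappa=(\kappa_1,\kappa_2)$, with $\kappa_1$ even and $\kappa_2$ odd. Then*
$$O^\kappa(f',y)=\Delta(b)\,O^\kappa(f,\iota y).$$

*Proof.* By (D1), there is a function $f''$ on $\mathcal X_r\times\mathcal X_s$ with
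$$O(f'',y')=\Delta(b')\,O(f,\iota y')$$
for all semisimple $y'$ over all $b'$ near $b$. The asserted identity holds for $f''$ term by term. After multiplication by a cutoff near $b$, the function $f'-f''$ is killed by all $SO\otimes SO^\varepsilon$. By Theorem 7.1 it is killed by $O^{\kappa_1}\otimes O^{\kappa_2}$. ∎

## 8. Proof of the Main Theorems

We return to the variety over a number field.

### 8.1. Geometric stabilization

Define
$$S_n(f)=\sum_{a\ \rm elliptic}\ \sum_{\kappa\in Z_a\ \rm even}O_a^\kappa(f),\qquad S_n^\varepsilon(f)=\sum_{a\ \rm elliptic}\ \sum_{\kappa\in Z_a\ \rm odd}O_a^\kappa(f),\tag{8.1}$$
with $S_0=S_0^\varepsilon=1$. The sums are finite, because $f$ is supported over a compact subset of $\mathfrak c_n(\mathbb A)$.

An even or odd idempotent remains so at every place. By Theorem 7.1, each term of $S_n$ is stable at every place, and each term of $S^\varepsilon_n$ is $\varepsilon$-stable at every place.

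*Proof of Theorem 1.1.* (1) By Proposition 4.1 and Lemma 2.2,
$$J_n^{\rm ell}(f)=\sum_{r+s=n}\ \sum_{(a_1,a_2)}\ \sum_{\kappa_1,\kappa_2}O_{a_1a_2}^{(\kappa_1,\kappa_2)}(f).$$
Here $a_1$ and $a_2$ are coprime elliptic polynomials of degrees $r$ and $s$, $\kappa_1$ is even and $\kappa_2$ is odd. There is a rational semisimple point over $a_1a_2$ exactly when there is one over $(a_1,a_2)$. By Corollary 7.2 and the product formula for $\Delta$, each term equals $(O^{\kappa_1}_{a_1}\otimes O^{\kappa_2}_{a_2})(f^{r,s})$. This proves (1).

(2) Let $f$ be definite at the real place $w$. Every $V$ that contributes is anisotropic, so $[H_V]$ is compact. Every submodule of a rational point has an orthogonal complement, so all rational points are semisimple. Their stabilizers are anisotropic. Thus $J_n(f)=J_n^{\rm ell}(f)$.

It remains to show that the non-coprime terms of $(S_r\otimes S_s^\varepsilon)(f^{r,s})$ vanish. Two transfers of $f_w$ have the same integrals $SO\otimes SO^\varepsilon$ at strongly regular points. By continuity they have the same integrals at all regular points. By stability, we may therefore replace $f_w^{r,s}$ with the transfer of Lemma 6.3. That function vanishes identically over $R=0$. ∎

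### 8.2. The spectral identity

Let $f$ be definite at $w$. Let $\Sigma$ be the set of finite unramified places that split in $E$ and at which $f_v=\mathbf 1$. Choose a place of $E$ above each $v\in\Sigma$. This identifies $G_V(F_v)$ with $\mathrm{GL}_{2n}(F_v)$.

The function
$$\Theta_{f,V}(g)=\sum_{j\in X_V(F)}f_V(g^{-1}jg)$$
is smooth on the compact space $[G_V]$. For a family $c=(c_v)_{v\in\Sigma}$ of Satake parameters, let $\mathrm{pr}_c$ be the orthogonal projection onto the $c$-eigenspace. Define
$$J_{n,c}(f)=\sum_V\int_{[H_V]}\mathrm{pr}_c\,\Theta_{f,V}(h)\,dh .$$
If $f$ comes from a function $\Phi$ on $G_V(\mathbb A)$, this equals
$$\sum_\pi\sum_\varphi\mathcal P_H(\pi(\Phi)\varphi)\,\overline{\mathcal P_H(\varphi)}.$$
Here $\mathcal P_H$ is the period over $[H_V]$, $\pi$ runs over the automorphic representations with parameters $c$, and $\varphi$ runs over an orthonormal basis of $\pi$. We define $J_{r,c_1}\otimes J_{s,c_2}$ in the same way on products.

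*Proof of Theorem 1.3.* Let $u$ be the second place. By (D2), we may choose $f_u^{r,s}$ to be pure. Choose $f_w^{r,s}$ to be definite, and $f_v^{r,s}=\mathbf 1$ for $v\in\Sigma$. By purity and Proposition 4.1,
$$(S_r\otimes S_s^\varepsilon)(f^{r,s})=(J_r\otimes J_s)(f^{r,s}).$$
This remains true if we change the components in $\Sigma$.

Let $\phi$ lie in the spherical Hecke algebra at the places of $\Sigma$. By Lemma 3.3, $\phi*f$ matches $\phi_P*f^{r,s}$. Apply Theorem 1.1(2) to $\phi*f$ and expand both sides spectrally:
$$\sum_c\hat\phi(c)\,J_{n,c}(f)=\sum_{r+s=n}\ \sum_{c_1,c_2}\hat\phi(c_1\oplus c_2)\,(J_{r,c_1}\otimes J_{s,c_2})(f^{r,s}).$$
The coefficients on both sides are absolutely summable, since they come from spectral expansions of smooth functions on compact quotients.

Unitary parabolic induction preserves unitarity. So all the parameters lie in the compact space $\prod_{v\in\Sigma}\widehat{\mathrm{GL}}_{2n}(F_v)_{\rm unr}$ of unitary unramified parameters. By the Stone–Weierstrass theorem, the functions $\hat\phi$ are dense in the continuous functions on this space. The two sides are therefore the same atomic measure. Comparing their masses at $c$ proves the theorem. ∎

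## References

[AG] A. Aizenbud, D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009).

[BP] R. Beuzart-Plessis, *A new proof of the Jacquet–Rallis fundamental lemma*, Duke Math. J. 170 (2021).

[CL] C. Chen, Z. Luo, *Fourier transform and endoscopic transfer on real Lie algebras*, arXiv:2508.04060.

[CZ] P.-H. Chaudouard, M. Zydor, *Le transfert singulier pour la formule des traces de Jacquet–Rallis*, Compos. Math. 157 (2021).

[HL] T. Hameister, S. Leslie, *Relative Hitchin fibrations and endoscopy for unitary Friedberg–Jacquet varieties*, arXiv:2610.30366.

[JR] H. Jacquet, S. Rallis, *Uniqueness of linear periods*, Compos. Math. 102 (1996).

[K1] R. Kottwitz, *Sign changes in harmonic analysis on reductive groups*, Trans. Amer. Math. Soc. 278 (1983).

[K2] R. Kottwitz, *Stable trace formula: elliptic singular terms*, Math. Ann. 275 (1986).

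[K3] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[K4] R. Kottwitz, *Shimura varieties and λ-adic representations*, in Automorphic forms, Shimura varieties, and L-functions I, Academic Press, 1990.

[K5] R. Kottwitz, *Transfer factors for Lie algebras*, Represent. Theory 3 (1999).

[LN] G. Laumon, B. C. Ngô, *Le lemme fondamental pour les groupes unitaires*, Ann. of Math. 168 (2008).

[L1] S. Leslie, *Endoscopy for unitary symmetric spaces*, arXiv:1910.09685.

[L2] S. Leslie, *The endoscopic fundamental lemma for unitary Friedberg–Jacquet periods*, Ann. of Math. 201 (2025).

[L3] S. Leslie, *On the stabilization of relative trace formulae: descent and the fundamental lemma*, Adv. Math. 394 (2022).

[L4] S. Leslie, *Symmetric varieties for endoscopic groups*, arXiv:2401.09156.

[LXZ1] S. Leslie, J. Xiao, W. Zhang, *Unitary Friedberg–Jacquet periods and their twists: fundamental lemmas*, arXiv:2503.09500.

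[LXZ2] S. Leslie, J. Xiao, W. Zhang, *Unitary Friedberg–Jacquet periods and their twists: relative trace formulas*, arXiv:2503.09664.

[S] G. Schwarz, *Smooth functions invariant under the action of a compact Lie group*, Topology 14 (1975).

[W1] J.-L. Waldspurger, *Le lemme fondamental implique le transfert*, Compos. Math. 105 (1997).

[W2] J.-L. Waldspurger, *Endoscopie et changement de caractéristique*, J. Inst. Math. Jussieu 5 (2006).

[Xi] J. Xiao, *Endoscopic transfer for unitary Lie algebras*, arXiv:1802.07624.

[Xu] H. Xue, *On the global Gan–Gross–Prasad conjecture for unitary groups: approximating smooth transfer of Jacquet–Rallis*, J. Reine Angew. Math. 756 (2019).

[ZC] C. Zhang, *On the smooth transfer for Guo–Jacquet relative trace formulae*, Compos. Math. 151 (2015).

[Z1] W. Zhang, *Fourier transform and the global Gan–Gross–Prasad conjecture for unitary groups*, Ann. of Math. 180 (2014).

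[Z2] W. Zhang, *Weil representation and arithmetic fundamental lemma*, Ann. of Math. 193 (2021).
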